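\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\pf}{\noindent\textbf{Proof.} }
\newcommand{\epf}{\hfill$\Box$\medskip}

\begin{document}

\begin{center}
{\large\bf Resurgence of the $1/N$ expansion of $\beta$ matrix models\\ in the multi-cut regime}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}{\bf Abstract}\end{center}

We prove that the $\frac1N$ expansion of $\beta$ matrix models with fixed filling fractions is resurgent. The result holds for every $\beta$, any number of cuts, and every off-critical polynomial potential whose spectral curve has at most nodes as singularities in the finite plane. For each cumulant of polynomial linear statistics, the Borel transform of the expansion converges and can be continued endlessly. Its singularities are integer combinations of the periods of the spectral curve and of $\frac\beta2$ times these periods. On the principal sheet only finitely many half-lines have to be removed, and they are determined by the saddle connections. The proof uses no determinantal or Pfaffian structure. It compares the monodromies of the expectation values of two powers of the characteristic polynomial.

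\medskip
\noindent\textbf{MSC Classification:} 60B20, 34M60, 40G10

\tableofcontents

\section{Introduction}

The subject of this article is the divergence of the large $N$ expansion of $\beta$ matrix models. Borot and Guionnet \cite{BG} proved that this expansion exists to all orders in the multi-cut regime with fixed filling fractions, and that its coefficients are those of the recursion of Chekhov and Eynard \cite{CE}. The series diverges in general, and its divergence is expected to be governed by the tunnelling of eigenvalues \cite{Dav,MSW}. In precise terms, the series should be \emph{resurgent} in the sense of \'Ecalle \cite{Eca}: its Borel transform should admit an endless analytic continuation, with singularities at the periods of the spectral curve. We refer to \cite{KoSo,IM} for forms of this conjecture at $\beta=2$. For $\beta\neq2$, Alexandrov, Mari\~no and Pioline \cite{AMP} predicted, in the language of refined topological strings, that each period gives two families of singularities, in the ratio $\frac\beta2$.

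The rigorous results of which we are aware are of two kinds. For $\beta=2$ and general spectral curves, Borot, Eynard and Giacchetto \cite{BEG} proved that the Borel transform converges near the origin. Continuation beyond this disc has been obtained for special curves. At $\beta=2$ these include the curves of hypergeometric type \cite{IK} and those of the Painlev\'e equations \cite{Pai}. For general $\beta$, the Weber curve, whose free energy is explicit, is treated in \cite{FO}. Hao and Neitzke \cite{HN} proposed a non-perturbative formula in any genus, but it relies on free fermions, which are not available for general $\beta$.

Here we prove endless continuation, and locate the singularities, for all $\beta$ and any number of cuts.

\subsection{Definitions}

\subsubsection{Model and cumulants}

We write $\hbar=\frac1N$ and $\kappa=\frac\beta2$. Let $\mathsf A_0,\ldots,\mathsf A_g$ be disjoint segments, and $\epsilon_0,\ldots,\epsilon_g>0$ with sum $1$. The model with fixed filling fractions is the probability measure proportional to
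$$
\prod_{i<j}|\lambda_i-\lambda_j|^{2\kappa}\prod_{i=1}^N e^{-\kappa NV(\lambda_i)}\,\dd\lambda_i,
$$
restricted to the configurations having $N\epsilon_h$ points in $\mathsf A_h$. The correlator $W_n(x_1,\ldots,x_n)$ is the joint cumulant of the variables $\sum_i(x_j-\lambda_i)^{-1}$. Under the assumptions below, it has an asymptotic expansion \cite[Theorem 1.3]{BG}
\begin{equation}\label{Wn}
W_n\sim\sum_{k\geq n-2}\hbar^k\,W_n^{\{k\}},
\end{equation}
whose coefficients depend smoothly on the $\epsilon_h$. From now on the $\epsilon_h$ are fixed and $W_n$ denotes the formal series \eqref{Wn}. For positive integers $p_1,\ldots,p_n$, we set
$$
C_{p_1,\ldots,p_n}(\hbar)=\oint\cdots\oint W_n(x_1,\ldots,x_n)\prod_{j=1}^n\frac{x_j^{p_j}\,\dd x_j}{2\ii\pi},
$$
with contours surrounding all the segments. This is the expansion of the joint cumulant of the $\sum_i\lambda_i^{p_j}$. Up to a factor $(-\kappa N)^n$, it is also the expansion of an $n$-th derivative of the free energy with respect to the potential. Its coefficients are Laurent polynomials in $\kappa$, so it makes sense for all $\beta\in\C^*$.

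\subsubsection{Borel transform}

The Borel transform of a formal Laurent series $f=\sum_kf_k\hbar^k$ is $\hat f(\xi)=\sum_{k\geq1}f_k\,\xi^{k-1}/(k-1)!$. On $\hbar\C[[\hbar]]$ it turns products into convolutions. All paths are Lipschitz. The following definition is taken from \cite{CNP}.

\begin{definition}\label{defres}
The series $f$ is \emph{resurgent with singularities in} $\Omega\subset\C$ if $\hat f$ converges near $0$ and, for every $L>0$, there is a finite set $\Omega_L\subset\Omega$ with the following property: $\hat f$ continues analytically along every path $(\xi(\theta))_{0\le\theta\le1}$ of length at most $L$ such that $\xi(0)=0$ and $\xi(\theta)\notin\Omega_L$ for $\theta>0$.
\end{definition}

\subsection{Assumptions and spectral curve}

\begin{hypothesis}\label{hyp}\mbox{}
\begin{itemize}
\item (Potential) $V$ is a real polynomial of even degree $d+1\geq4$, with positive leading coefficient.
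\item (Off-critical $(g+1)$-cut regime) $V$ satisfies \cite[Hypothesis 1.1]{BG} on $\mathbb R$. That is, its equilibrium measure is supported on $g+1$ segments, its density is positive inside them and vanishes like a square root at the edges, and the effective potential is minimal only on the support. The $\mathsf A_h$ are small neighbourhoods of these segments, and the $\epsilon_h$ are close enough to their equilibrium values for \eqref{Wn} to hold.
\item (Nodes) The polynomial $M$ in \eqref{curve} has simple zeroes.
\end{itemize}
\end{hypothesis}

The function $W_1^{\{-1\}}$ is the Stieltjes transform of the equilibrium measure with the given filling fractions. We denote its support by $\mathsf S=\bigcup_h[\alpha_h^-,\alpha_h^+]$. Then
\begin{equation}\label{curve}
y(x):=\frac{V'(x)}2-W_1^{\{-1\}}(x)=M(x)\prod_{h=0}^g\sqrt{(x-\alpha_h^-)(x-\alpha_h^+)},
\end{equation}
where $M$ is a polynomial of degree $d-g-1$ which does not vanish on $\mathsf S$. Its zeroes are called \emph{nodes}.

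Let $\Sigma$ be the Riemann surface of $y$, without its two points above $\infty$. Let $\mathcal Z\subset\Sigma$ be the set of zeroes of the one-form $\dd u=-2y\,\dd x$, and $X=\Sigma\setminus\mathcal Z$. The primitive $u$ is a local coordinate on $X$, and $|\dd u|$ is a complete flat metric on $\Sigma$ with cone points at $\mathcal Z$.

The \emph{period} of a path between two points of $\mathcal Z$, possibly equal, is the integral of $\dd u$ along it. We denote by $\Lambda\subset\C$ the group generated by the periods. A \emph{saddle connection} is such a path which avoids $\mathcal Z$ except at its ends, and along which $u$ describes a straight segment. Let $\Lambda_{\rm sc}\subset\Lambda\setminus\{0\}$ be the set of periods of saddle connections. It is symmetric, and it is finite because two points of the $x$-plane are joined by only one geodesic of $|y\,\dd x|$ \cite[\S14]{Str}.

\subsection{Main results}

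\begin{theorem}\label{th1}
Assume Hypothesis~\ref{hyp}. For every $\beta\in\C^*$, each series $C_{p_1,\ldots,p_n}$ is resurgent, with singularities in $\Lambda+\frac\beta2\Lambda$.
\end{theorem}

\begin{theorem}\label{th2}
Under the same assumptions, the Borel transform of $C_{p_1,\ldots,p_n}$ extends holomorphically to the star-shaped domain
$$
\mathcal S_\kappa=\C\setminus\bigcup_{\omega\in\Lambda_{\rm sc}}\Big([1,\infty)\,\omega\ \cup\ [1,\infty)\,\kappa\omega\Big).
$$
\end{theorem}

The largest disc centred at $0$ in $\mathcal S_\kappa$ gives a bound on the large orders.

\begin{corollary}
If $c_k$ is the coefficient of $N^{-k}$ in $C_{p_1,\ldots,p_n}$, then
$$
\limsup_{k\to\infty}\Big(\frac{|c_k|}{k!}\Big)^{1/k}\leq\frac1{\min(1,|\kappa|)\,\min_{\omega\in\Lambda_{\rm sc}}|\omega|}.
$$
\end{corollary}

\subsection{Comments}

Each cut is a saddle connection, with periods $\pm2\ii\pi\epsilon_h$. So is the real segment from an edge to the nearest node in the adjacent gap. Its period is, up to sign, the height $\omega$ of the barrier of the effective potential, and $e^{-N\kappa\omega}$ is the cost of bringing one eigenvalue to the top of the barrier. The theorems thus confine the singularities to the expected tunnelling actions and their dual counterparts. In particular, all directions of the Borel plane but finitely many are free of singularities.

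Some questions are not settled here. We do not prove that the Borel transforms grow at most exponentially, so we do not claim Borel summability. We do not compute the Stokes constants, nor show that every allowed singularity occurs. Finally, the free energy is treated through its derivatives with respect to the potential, and its $V$-independent normalisation is not covered.

\subsection{Strategy of the proof}

We perturb $V$ by $\sum_{j=1}^{d-1}t_jx^j$ and call $z(t)\in\C[[t,\hbar]]$ the partition function, divided by its exponentially large factor. For exactly two non-zero values of $c$, namely $1$ and $-\kappa$, the expectation value of $\prod_i(x-\lambda_i)^c$ satisfies a closed equation of order two in $x$ and one in $t$ (Section~\ref{S2}). These are the equations of Belavin, Polyakov and Zamolodchikov \cite{BPZ}; see \cite{ACDKV} for their use in $\beta$-ensembles.

The monodromy of these expectation values around each cut or node is known, because the filling fractions are fixed. This gives linear equations $T_{h,c}\,z=z$, where $T_{h,c}$ is an explicit series of iterated integrals acting on functions of $t$ (Section~\ref{S3}). It is an operator-valued version of the Bremmer series \cite{Bre} of WKB analysis. For the resurgence of scalar WKB series, see \cite{Vor,Nik}.

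In Section~\ref{S4} we continue the Borel transforms of the iterated integrals, with bounds which are summable over the number of integrations. We deform the domains of integration by Lipschitz flows, a technique developed by Sauzin and Kamimoto \cite{Sau,KS} for convolution products. The iterated integrals require a different vector field, which is constructed in Proposition~\ref{deform}.

To leading order, $T_{h,c}$ translates $t$ by a vector of size $\hbar$. Solving one such difference equation would require control of $z$ far away in $t$. But the steps for the two values of $c$ have ratio $-\kappa$, and a B\'ezout identity combines the two equations into a first order system, which can be solved locally (Section~\ref{S5}). The use of two incommensurate shifts is inspired by Teschner's computation in Liouville theory \cite{Tes}, and identities of this kind belong to the theory of \cite{Hor}. The B\'ezout identity fails for rational $\kappa$. These values, which include $\beta=1,2,4$, are recovered by the Cauchy formula in $\kappa$.

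Throughout, $C$ denotes constants which may change from line to line. All of them can be chosen locally uniformly in $\kappa\in\C^*$, unless stated otherwise.

\section{Dyson--Schwinger equations for the kernels}\label{S2}

\subsection{Formal kernels}

We use three properties of the coefficients in \eqref{Wn}.
\begin{itemize}
\item[(P1)] $W_n^{\{k\}}$ is holomorphic on $(\C\setminus\mathsf S)^n$. Except for $W_1^{\{-1\}}$, it is $O(x_j^{-2})$ at infinity and has zero period around each cut \cite[\S1.4 and Proposition 5.6]{BG}.
\item[(P2)] $W_n^{\{k\}}$ is a Laurent polynomial in $\kappa$, and $W_1^{\{-1\}}$ is independent of $\kappa$ \cite[\S1.5]{BG}.
\item[(P3)] The series $W_n$ satisfy the Dyson--Schwinger equations \cite[Theorems 4.1 and 4.2]{BG} without boundary terms, these being exponentially small \cite[Proposition 3.4]{BG}.
\end{itemize}
By (P2), property (P3) extends from $\kappa>0$ to $\kappa\in\C^*$.

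For $\varphi$ holomorphic near $\mathsf S$, let
$$
\mathcal F[\varphi]=\sum_{n\geq1}\frac1{n!}\oint\cdots\oint W_n(x_1,\ldots,x_n)\prod_{j=1}^n\frac{\varphi(x_j)\,\dd x_j}{2\ii\pi}.
$$
Derivatives of $e^{\mathcal F[\varphi]}$ with respect to $\varphi$, divided by $e^{\mathcal F[\varphi]}$, define formal expectation values $\langle\cdot\rangle_\varphi$ of products of linear statistics. Put $G_r=\sum_i(x-\lambda_i)^{-r}$. The equations (P3) are the expansion in powers of $\varphi$ of the integration by parts formula
\begin{equation}\label{DS}
\Big\langle\kappa G_1^2+(1-\kappa)G_2+\sum_i\frac{\varphi'(\lambda_i)-\kappa\hbar^{-1}V'(\lambda_i)}{x-\lambda_i}\Big\rangle_\varphi=0 .
\end{equation}

Let $t=(t_1,\ldots,t_{d-1})$ be formal variables and $V_t(x)=V(x)+\sum_jt_jx^j$. We take
$$
\varphi(\lambda)=-\kappa\hbar^{-1}\sum_{j=1}^{d-1}t_j\lambda^j+c\ln(x-\lambda),\qquad\Psi_c(x,t)=e^{\mathcal F[\varphi]} .
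$$
Since $W_n=O(\hbar^{n-2})$, the terms of $\mathcal F[\varphi]$ containing $r$ logarithms are $O(\hbar^{r-2})$, and each monomial in $t$ and $\hbar$ receives finitely many contributions. Hence
\begin{equation}\label{Psi}
\Psi_c=\exp\big(\hbar^{-2}F_{-2}(t)+\hbar^{-1}F_{-1}(t)+c\hbar^{-1}s(x,t)\big)\,\chi_c,\qquad\chi_c=z(t)\,e^{\sigma_c(x,t)} .
\end{equation}
Here $z\in\C[[t,\hbar]]$ collects the remaining terms without logarithm. It does not depend on $c$, and $z|_{t=0}=1$. We have $s=\ln x+O(1/x)$. By (P1), the coefficients of $\sigma_c$, as a series in $t$ and $\hbar$, are single-valued holomorphic functions on $(\C\cup\{\infty\})\setminus\mathsf S$ which vanish at $\infty$.

Define polynomials $R_j$, of degree exactly $d-1-j$ in $x$, and an operator $D$ by
$$
\frac{V_t'(x)-V_t'(\lambda)}{x-\lambda}=\sum_{j=0}^{d-1}R_j(x,t)\lambda^j,\qquad D=\sum_{j=1}^{d-1}R_j(x,t)\,\partial_{t_j}.
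$$
From now on $c\in\{1,-\kappa\}$ and $\hbar_c=\hbar/c$. Primes denote derivatives in $x$.

\begin{lemma}
We have
\begin{equation}\label{BPZ}
\hbar_c^2\Psi_c''-V_t'\,\hbar_c\Psi_c'+R_0\Psi_c-\kappa^{-1}\hbar^2D\Psi_c=0 .
\end{equation}
\end{lemma}

\pf With our choice of $\varphi$, Equation \eqref{DS} reads
$$
\Big\langle\kappa G_1^2+(1-\kappa-c)G_2-\kappa\hbar^{-1}V_t'(x)G_1+\kappa\hbar^{-1}\sum_{j=0}^{d-1}R_j\sum_i\lambda_i^j\Big\rangle_\varphi=0 .
$$
For $c\in\{1,-\kappa\}$, the first two terms equal $\kappa c^{-2}(c^2G_1^2-cG_2)$, with expectation $\kappa c^{-2}\Psi_c''/\Psi_c$. Besides, $\langle G_1\rangle_\varphi=c^{-1}\Psi_c'/\Psi_c$, and $\langle\sum_i\lambda_i^j\rangle_\varphi=-\kappa^{-1}\hbar\,\partial_{t_j}\Psi_c/\Psi_c$ for $1\le j\le d-1$. The term $j=0$ is given by $\sum_i1=\hbar^{-1}$. \epf

\subsection{The leading orders}

Put $y(x,t)=\frac12V_t'-s'$, which reduces to \eqref{curve} at $t=0$. Inserting \eqref{Psi} in \eqref{BPZ}, the leading order gives
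\begin{equation}\label{lead}
y^2=\tfrac14(V_t')^2-R_0+\kappa^{-1}DF_{-2},
\end{equation}
and what remains is
\begin{equation}\label{chi}
\hbar_c\chi_c''-2y\chi_c'+\mu_c\chi_c-\frac c\kappa\,\hbar D\chi_c=0,\qquad\mu_c=s''-\frac c\kappa DF_{-1}-\frac{c^2}\kappa Ds .
\end{equation}

There are $g+1$ cuts and $d-g-1$ nodes. We choose small contours $\mathcal A_1,\ldots,\mathcal A_{d-1}$ around all but one of these $d$ objects, and set
$$
\ell_{h,j}(t)=\oint_{\mathcal A_h}\frac{R_j(x,t)\,\dd x}{2y(x,t)},\qquad1\le h,j\le d-1 .
$$

\begin{lemma}\label{analytic}
The matrix $\ell(0)$ is invertible. The series $F_{-2}$ and $F_{-1}$ converge near $t=0$. Moreover $\oint_{\mathcal A_h}\mu_c\,\dd x/y=0$ for all $h$.
\end{lemma}

\pf The polynomials $R_1,\ldots,R_{d-1}$ form a basis of the polynomials of degree at most $d-2$. Let $R$ be such a polynomial, and assume that $R\,\dd x/y$ has zero period along each $\mathcal A_h$ at $t=0$. As $R/y=O(x^{-2})$, the period around the omitted object vanishes too. The residues at the nodes vanish, so $M$ divides $R$. Then $R\,\dd x/y$ is a holomorphic one-form on the compactification of $\Sigma$ with zero periods around the cuts, hence $R=0$. Thus $\ell(0)$ is invertible.

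By (P1), the periods $\oint_{\mathcal A_h}y\,\dd x$ are independent of $t$. Through \eqref{lead}, this is a system of analytic equations for the unknowns $\kappa^{-1}\partial_{t_j}F_{-2}$, with Jacobian matrix $\ell(0)$. By the implicit function theorem, its formal solution converges.

The order $\hbar^0$ of \eqref{chi} says that $\mu_c/2y$ is the $x$-derivative of the order $\hbar^0$ of $\sigma_c$, so its periods vanish. This is a linear system for the $\partial_{t_j}F_{-1}$, with matrix proportional to $\ell(t)$ and analytic right-hand side. Hence $F_{-1}$ converges. \epf

\subsection{The flat coordinate}

Let $\tilde X$ be the universal cover of $X$. By \eqref{lead} and Lemma~\ref{analytic}, the functions $y$, $s$ and
$$
u(x,t)=2s(x,t)-V_t(x),\qquad u'=-2y,
$$
continue to any compact subset of $\tilde X$, and are analytic in $t$ on a polydisc depending on this subset. We use $(u,t)$ as variables instead of $(x,t)$, and regard $u$ as the flat coordinate of the \emph{fixed} surface $\tilde X$. Taylor coefficients in $t$ at fixed $u$ are then holomorphic functions on $\tilde X$.

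Set $\mathsf b=\hbar_c\partial_u\chi_c$ and $\mathsf a=\chi_c+\mathsf b$. Equation \eqref{chi} becomes
\begin{equation}\label{system}
\partial_u\mathsf a=\mathsf f,\qquad\mathsf b+\hbar_c\partial_u\mathsf b=\hbar_c\mathsf f,\qquad\mathsf f=\mathsf p\,\mathsf a+\mathsf q\,\mathsf b,
\end{equation}
where $\mathsf p$ and $\mathsf q$ are the operators
\begin{equation}\label{pq}
\mathsf p=\frac1{4y^2}\Big(-\mu_c+\frac c\kappa\sum_{j=1}^{d-1}R_j\,\hbar\partial_{t_j}\Big),\qquad\mathsf q=\frac{2y'+c^2\kappa^{-1}Du}{4y^2}-\mathsf p .
\end{equation}
Here $\partial_{t_j}$ is taken at fixed $u$, while $Du$ is computed at fixed $x$. Order by order in $\hbar$ and $t$, the system \eqref{system} is a sequence of linear differential equations with holomorphic coefficients. Therefore $\mathsf a$ and $\mathsf b$ continue to $\tilde X$.

\section{Transport around the cuts}\label{S3}

\subsection{Loops and iterated integrals}

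Consider a path in the first sheet $\C\setminus\mathsf S$ which comes from $\infty$ along a straight ray of the coordinate $u$, turns around $\mathcal A_h$, and goes back the same way. An \emph{$h$-loop} is a $\mathcal C^2$ path $\gamma:\mathbb R\to X$, parametrised by arc length, obtained from it by a compactly supported homotopy in $X$. We lift it to $\tilde X$. A \emph{tube} is the union of a compact subset of $\tilde X$ and of neighbourhoods of bounded width of the far parts of the two ends of $\gamma$.

Along the ends we have $|y|\asymp|x|^d$ and $|u|\asymp|x|^{d+1}$. Moreover $\mu_c$ and the $R_j$ with $j\geq1$ are $O(x^{d-2})$, and $Du=O(x^{d-1})$. These estimates are uniform for $t$ in a fixed polydisc, on which $x(u,t)=x(u,0)+O(1/x)$. Define
$$
w(u)=(1+|u|)^{-1-\frac1{d+1}},
$$
which is integrable along $\gamma$. We obtain:
\begin{equation}\label{decay}
\parbox{0.85\textwidth}{\emph{On each tube, the coefficients of $\mathsf p$ and $\mathsf q$ are holomorphic for $t$ in a fixed polydisc. Those of $\mathsf p$ are $O(w(u))$, and those of $\mathsf q$ are bounded.}}
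\end{equation}

Let $\mathcal J$ be the primitive in $u$ vanishing at the initial end of $\gamma$, and
$$
\mathcal G=\hbar_c(1+\hbar_c\partial_u)^{-1}=\sum_{k\geq0}(-1)^k\hbar_c^{k+1}\partial_u^k .
$$
If $f$ is independent of $\hbar$, the Borel transform of $\mathcal Gf(u)$ with respect to $\hbar_c$ is $f(u-\xi)$. The solution of \eqref{system} with initial value $z$ satisfies $\mathsf a=z+\mathcal J\mathsf f$ and $\mathsf b=\mathcal G\mathsf f$. This leads us to define
\begin{equation}\label{T}
T_{h,c}=1+\int_\gamma\dd u\,\sum_{n\geq1}(\mathsf p\mathcal J+\mathsf q\mathcal G)^{n-1}\mathsf p .
\end{equation}

We describe the terms of \eqref{T} by \emph{words}. A word has $n$ vertices $u_1,\ldots,u_n$. Each edge $(u_i,u_{i+1})$ is either \emph{free} (a factor $\mathcal J$) or \emph{weighted} (a factor $\mathcal G$). We add an infinite free edge before $u_1$ and another after $u_n$. The vertex $u_i$ carries the operator $\mathsf p_i=\mathsf p(u_i)$ if the edge preceding it is free, and $\mathsf p_i=\mathsf q(u_i)$ otherwise. The maximal groups of vertices joined by weighted edges are the \emph{clusters}. If there are $k$ clusters and $m$ weighted edges, then $k+m=n$, and only the first vertex of each cluster carries $\mathsf p$.

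Assume $m\geq1$. Take $v_1\leq\cdots\leq v_k$ in $\mathbb R$, and numbers $\varsigma_e\geq0$ with sum $1$, indexed by the weighted edges. For $\xi$ small and $u_i$ in the $j$-th cluster, put
\begin{equation}\label{chain}
u_i=\gamma(v_j)-\xi\sum_{e\text{ after }u_i}\varsigma_e .
\end{equation}
This defines a chain $\Delta(\xi)\subset\tilde X^n$ of real dimension $n-1$. It lies in the level set $\{\Xi=\xi\}$ of the function
$$
\Xi=\sum_{(u_i,u_{i+1})\text{ weighted}}(u_{i+1}-u_i),
$$
and its boundary lies in the diagonals $\{u_i=u_{i+1}\}$. For $q$ holomorphic on $\tilde X^n$, we define $I[q]\in\hbar\C[[\hbar]]$ by
\begin{equation}\label{I}
\hat I[q](\xi)=\xi^{m-1}\int q(u_1,\ldots,u_n)\prod_{j=1}^k\dd u(\gamma(v_j))\,\dd\varsigma=\int_{\Delta(\xi)}q\,\frac{\dd u_1\wedge\cdots\wedge\dd u_n}{\dd\Xi},
\end{equation}
the last equality fixing the orientation. For a tube $K$, let $\|q\|_K$ be the supremum over $K^n$ of $|q|/\prod w(u_i)$, where the product runs over the vertices carrying $\mathsf p$. If $\Delta(\xi)\subset K^n$ and $\xi$ is bounded, then
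\begin{equation}\label{Ibound}
|\hat I[q](\xi)|\leq\frac{C^k}{k!}\,\frac{|\xi|^{m-1}}{(m-1)!}\,\|q\|_K\leq\frac{C^n}{n!}\,\|q\|_K .
\end{equation}

By the expression of $\mathcal G$ in the Borel plane, the contribution of the word to \eqref{T} is $I[\mathsf p_n\cdots\mathsf p_1](\hbar_c)$. This notation means that we expand the product of operators in monomials $t^\alpha\hbar^k(\hbar\partial_t)^{\alpha'}$, and apply $I$ to each coefficient. We denote by $T^0_{h,c}$ the sum of $1$ and of the words without weighted edges.

\subsection{Two families of linear equations}

\begin{proposition}\label{Tz}
For $1\leq h\leq d-1$ and $c\in\{1,-\kappa\}$, we have $T_{h,c}\,z=z$.
\end{proposition}

\pf By \eqref{decay}, the coefficient of a given monomial in $t$ and $\hbar$ in $\mathsf p_n\cdots\mathsf p_1z$ has norm $O(C^n)$. By \eqref{Ibound}, and the same estimate with the last integration left undone, the series $\mathsf f=\sum_n(\mathsf p\mathcal J+\mathsf q\mathcal G)^{n-1}\mathsf p\,z$ converges coefficientwise near $\gamma$. It gives a solution of \eqref{system} in which $\mathsf a$ tends to $z$ at the initial end and to $T_{h,c}z$ at the final end.

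A solution is determined by the initial limit of $\mathsf a$. Indeed, consider the lowest order in $\hbar$ of the difference of two solutions with the same limit. At this order $\mathsf b$ vanishes, and $\mathsf a$ solves a homogeneous equation with integrable coefficient and zero initial value.

By \eqref{Psi}, the solution built from $\chi_c$ is single-valued on the first sheet, and $\mathsf a\to z$ as $x\to\infty$. Its continuation along $\gamma$ depends only on the homotopy class of $\gamma$. So its limit is $z$ at both ends. \epf

\section{Analytic continuation of the iterated integrals}\label{S4}

\subsection{Continuation along segments}

\begin{proposition}\label{straight}
Assume that $[0,1]\,\xi_*$ does not meet $\Lambda_{\rm sc}$. There are an $h$-loop, a tube $K$ and a convex neighbourhood of $[0,1]\,\xi_*$ on which, for all words with $m\geq1$, the function $\hat I[q]$ is holomorphic and bounded by $C^n\|q\|_K/n!$.
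\end{proposition}

\pf From a point $P\in X$ we can draw the segment $P-[0,1]\xi_*$ in $X$, unless $P$ lies on one of the finitely many segments $a+[0,1]\xi_*$ issued from the points $a\in\mathcal Z$. By assumption these segments meet no other point of $\mathcal Z$, nor $a$ again. Being parallel, they form disjoint embedded stars centred at the points of $\mathcal Z$. Hence any $h$-loop can be pushed off them by a homotopy in $X$.

For the resulting loop, $\gamma(v)-\xi$ is defined for all $v$ and all $\xi\in[0,1]\xi_*$. By compactness, and because the ends are far from $\mathcal Z$, the same holds for $\xi$ in a convex neighbourhood. Formulas \eqref{chain}--\eqref{Ibound} then apply on this neighbourhood. \epf

\subsection{Continuation along arbitrary paths}

We shall use the classical principle of deformation of chains, in the Lipschitz form of \cite{Sau}. Let $\Delta(\xi)$ be a Lipschitz chain of dimension $n-1$ in $\{\Xi=\xi\}$, whose boundary lies in a fixed union of complex hypersurfaces transverse to the level sets. The integral over $\Delta(\xi)$ of a holomorphic $n$-form divided by $\dd\Xi$ is invariant under homotopies of such chains within a level set. If $\Delta(\xi)$ is Lipschitz in $\xi$, the integral is holomorphic in $\xi$. Both facts follow from Stokes' theorem, together with Morera's theorem for the second, since the forms involved are closed and vanish on the hypersurfaces for reasons of dimension. Our chains are not compact, but the boundary terms at infinity vanish thanks to the weight $w$. Consequently, a flow which carries $\Delta(\xi)$ along a path, and along short segments issued from it, gives the analytic continuation of the integral along this path.

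\begin{proposition}\label{deform}
For every $L>0$ there are an $h$-loop, a finite symmetric set $E\subset\Lambda$ containing $0$, and $\rho>0$, with the following property. For every $\delta>0$ there are a tube $K$ and a constant $C$ such that, for all words with $m\geq1$:
\begin{itemize}
\item $\hat I[q]$ is holomorphic for $|\xi|\leq\rho$;
\item it continues along every path which starts in this disc, has length at most $L$, and stays at distance at least $\delta$ from $E$;
\item on the disc and along these paths, $|\hat I[q]|\leq C^n\|q\|_K/n!$.
\end{itemize}
\end{proposition}

\pf \emph{Step 1: the sets.} Fix a lifted $h$-loop $\gamma^0$. Let $Z\subset\C$ be the set of values taken by the continuation of $u$ at the points of $\mathcal Z$ which can be reached from $\gamma^0$ by a path of length at most $L+5$. Only a compact part of $\gamma^0$ is involved, and $\Sigma$ is complete, so $Z$ is finite. Differences of elements of $Z$ belong to $\Lambda$. We move a compact part of $\gamma^0$ by less than $1$ to obtain an $h$-loop $\gamma$ such that $u\circ\gamma$ avoids $Z$. We choose $\rho<1$ with $\dist(u\circ\gamma,Z)\geq2\rho$, and set
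$$
E=\Big\{\sum_i(a_i'-a_i)\ :\ a_i,a_i'\in Z,\ \ \sum_i|a_i'-a_i|\leq2L+5\Big\}.
$$
This is a finite set.

Let $\xi(\theta)$ be a path with $|\xi(0)|\le\rho$, of length at most $L+1$, and at distance at least $\delta/2$ from $E$. This class contains the paths of the statement and their extensions by short segments. We may assume $\delta\leq1$.

To a point of $\Delta(\xi(0))$ we associate the path $\Phi$ in the $u$-plane which runs through $u_1,\ldots,u_n$. It is made of straight segments for the weighted edges, and of translated arcs of $\gamma$ for the free edges. Its $n-1$ bounded pieces are parametrised by $[0,1]$ with constant speed, and its two infinite pieces by arc length from their finite end. We are going to deform $\Phi$ as a whole, in the affine Banach space of continuous paths with distance
$$
\|\Phi-\tilde\Phi\|=|u_1-\tilde u_1|+\int|\Phi'-\tilde\Phi'| .
$$
Let $\mathsf W$ and $\mathsf F$ be the weighted and the free parts of the parameter set. We denote arc length along $\Phi$ by $l$, and the length of a subset by $|\cdot|$. Then $\Xi=\int_{\mathsf W}\dd\Phi$.

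\medskip\noindent\emph{Step 2: the vector field.} Let $\eta(s)=\min(1,\dist(\Phi(s),Z))$. It is $1$-Lipschitz with respect to arc length, and we only consider paths with $\inf\eta>0$. Define a finite positive measure on $\mathsf W\times\mathsf F$ by
$$
\dd\pi(s,s')=k(s,s')\,\dd l(s)\,\dd l(s'),\qquad k(s,s')=\frac{\big(\frac12\eta(s)-l(s,s')\big)_+}{\eta(s)^2},
$$
where $l(s,s')$ is the length between $s$ and $s'$. Let $|\pi|$ be its mass. If $k(s,s')\neq0$ and $s''$ lies between $s$ and $s'$, then $\eta(s)/\eta(s'')\in[\frac23,2]$. It follows that the two marginals of $\pi$ have densities at most $\frac14$ and $\frac32$ with respect to $\dd l$. Set
$$
\mathsf v(s_0)=\pi\{s\leq s_0\}-\pi\{s'\leq s_0\}.
$$
Only the pairs $(s,s')$ separated by $s_0$ contribute, and for them $l(s_0,s')\leq\eta(s_0)$. Therefore
\begin{equation}\label{v}
|\mathsf v|\leq|\pi|,\qquad|\mathsf v|\leq3\eta,\qquad|\dd\mathsf v|\leq\tfrac32\,\dd l,\qquad\int_{\mathsf W}\dd\mathsf v=\int_{\mathsf W}|\dd\mathsf v|=|\pi| .
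\end{equation}

\medskip\noindent\emph{Step 3: a lower bound for the mass.} We claim that there is an absolute constant $c_0>0$ such that, if $|\mathsf W|\leq L+2$,
\begin{equation}\label{mass}
|\pi|\geq c_0\min\big(1,\dist(\Xi,E)\big).
\end{equation}
Cut the path into consecutive arcs $J_i$, $i\in\mathbb Z$, of length $\eta_i/10$, where $\eta_i$ is the value of $\eta$ at the initial point of $J_i$. Let $w_i$ and $f_i$ be the weighted and free lengths in $J_i\cup J_{i+1}$. On this double arc, $\eta/\eta_i\in[0.79,1.21]$ and $k\geq0.12/\eta_i$. Since $w_i+f_i\geq0.19\,\eta_i$, we get
$$
\sum_i\min(w_i,f_i)\leq C\sum_i\frac{w_if_i}{\eta_i}\leq C|\pi|,
$$
with absolute constants.

Let $Y$ be the union of the arcs $J_i$ of which more than half is weighted. It has finitely many components, and $|Y|\leq2|\mathsf W|$. The minority part of $J_i$ has length at most $\min(w_i,f_i)$. If exactly one of $J_i$ and $J_{i+1}$ belongs to $Y$, then $\min(w_i,f_i)\geq0.04\,\eta_{i+1}$. Hence
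$$
|Y\triangle\mathsf W|+\sum_{s\in\partial Y}\eta(s)\leq C_1|\pi|,
$$
with $C_1$ absolute. Assume $C_1|\pi|<1$. Each endpoint $s$ of a component of $Y$ is then at distance $\eta(s)$ from a point of $Z$. Replacing $\mathsf W$ by $Y$, and these endpoints by the nearby points of $Z$, we find that $\Xi$ is within $C_1|\pi|$ of a sum $\sum(a_i'-a_i)$ with $\sum|a_i'-a_i|\leq2|\mathsf W|+1$. This sum is in $E$, and \eqref{mass} follows.

\medskip\noindent\emph{Step 4: the flow.} We solve
\begin{equation}\label{flow}
\partial_\theta\Phi=\dot\xi(\theta)\,\frac{\mathsf v}{|\pi|}.
\end{equation}
As long as the solution exists, \eqref{v} gives $\Xi=\xi(\theta)$ and $|\mathsf W|\leq\rho+L+1$. Hence $|\pi|\geq c_0\delta/2$ by \eqref{mass}. Again by \eqref{v}, each point of the path travels a distance at most $L+1$, we have
$$
\eta\geq\eta_{\min}:=\rho\,e^{-6(L+1)/(c_0\delta)},
$$
and a piece of zero length keeps zero length.

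In a neighbourhood of the region defined by these bounds, the vector field is Lipschitz, with a constant independent of the word and of the positions $v_j$. Indeed, let $\|\Phi-\tilde\Phi\|\leq\frac12$. The quantities $\eta(s)$ and $l(s,s')$ for the two paths differ by at most $\|\Phi-\tilde\Phi\|$. So the two kernels are bounded by $C$, are supported in $\{l(s,s')\leq1\}$, and differ by at most $C\|\Phi-\tilde\Phi\|$. The two arc length measures differ in total variation by at most $\|\Phi-\tilde\Phi\|$. Since $|\mathsf W|$ is bounded, $\pi$ is a Lipschitz function of $\Phi$ for the total variation norm. So are $|\pi|$ and $\dd\mathsf v$, which is the difference of the marginals. The flow therefore exists up to $\theta=1$, and it is $C$-Lipschitz.

By the definition of $Z$, the motion of each vertex lifts to $\tilde X$, and remains at distance at least $\eta_{\min}$ from $\mathcal Z$. The vertices thus stay in a tube $K$ depending only on $L$ and $\delta$. We have obtained a deformation of $\Delta(\xi(0))$ in $K^n$, which lies in $\{\Xi=\xi(\theta)\}$ and keeps its boundary in the diagonals. It provides the analytic continuation of \eqref{I}.

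\medskip\noindent\emph{Step 5: the estimate.} At $\theta=0$, the derivative of $\Phi$ with respect to any one of the parameters $v_j$ or $\varsigma_e$ has norm at most $C$. Indeed, only two pieces and possibly $u_1$ are affected, and $\gamma$ has finite total curvature. By Step 4 the same bound holds for all $\theta$.

Up to sign, the form $\dd u_1\wedge\cdots\wedge\dd u_n/\dd\Xi$ is the wedge product of $\dd u_1$ and of the differentials of the increments $u_{i+1}-u_i$, one weighted increment being omitted. In these coordinates each column of the Jacobian matrix of the chain has $\ell^1$ norm at most $C$, so its determinant is at most $C^n$. The first vertex of the $j$-th cluster stays within $L+2$ of $\gamma(v_j)$, so its weight is at most $Cw(\gamma(v_j))$. We conclude as in \eqref{Ibound}. \epf

\subsection{Products}

The next lemma is a version of the estimates of \cite{Sau,KS}, and we recall their argument. Let $\Omega\subset\C$ be a finite set containing $0$, whose other elements have modulus greater than $2\rho$. Let $\mathcal P(\Omega,\delta,L)$ be the set of paths which start in $\{|\xi|\leq\rho\}$, have length at most $L$, and stay at distance at least $\delta$ from $\Omega$. For $f\in\hbar\C[[\hbar]]$, let $\|f\|_{\Omega,\delta,L}$ be the supremum of $|\hat f|$ on this disc and along these paths. It is infinite by convention if some continuation does not exist. Put
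$$
\Omega^+=\Big\{\sum_i\omega_i\ :\ \omega_i\in\Omega,\ \ \sum_i|\omega_i|\leq2(L+\rho)\Big\}.
$$

\begin{lemma}\label{product}
There are $\delta'>0$ and $C$, depending only on $\rho$, $\delta$ and $L$, such that for all $m\geq1$,
$$
\|f_1\cdots f_m\|_{\Omega^+,\delta,L}\leq\frac{C^m}{(m-1)!}\prod_{i=1}^m\|f_i\|_{\Omega,\delta',L}.
$$
\end{lemma}

\pf On the disc, the Borel transform of the product is the integral of $\prod_i\hat f_i(\xi_i)$ over the simplex $\{\xi_i=\varsigma_i\xi\}$, and the bound is immediate. Along a path in $\mathcal P(\Omega^+,\delta,L)$, we move the simplex by
$$
\dot\xi_i=\dot\xi\,\frac{\eta(\xi_i)}{\sum_j\eta(\xi_j)},\qquad\eta=\dist(\cdot,\Omega).
$$
The faces $\{\xi_i=0\}$ are preserved, and $\sum_i|\xi_i|\leq L+\rho$. The point of $\Omega$ nearest to $\xi_j$ has modulus at most $2|\xi_j|$, so $\sum_j\eta(\xi_j)\geq\dist(\xi,\Omega^+)\geq\delta$. Hence $\eta(\xi_i)$ changes at most by a factor $e^{L/\delta}$. Either $\xi_i$ remains in the disc, or it describes a path in $\mathcal P(\Omega,\delta',L)$ with $\delta'=\rho e^{-2L/\delta}$. The vector field is Lipschitz in $\ell^1$ norm with constant $2|\dot\xi|/\delta$, so the Jacobian is at most $(2\rho e^{2L/\delta})^{m-1}$. The simplex of parameters has volume $1/(m-1)!$. \epf

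\section{Inversion and proof of the main results}\label{S5}

\subsection{Norms and operators of short range}

Let $\mathcal U$ be a chain of discs along a path issued from $0$, glued consecutively into a simply connected Riemann surface over $\C$. A normed space $\mathcal V\subset\hbar\C[[\hbar]]$ is \emph{adapted to} $\mathcal U$ if $\|\hbar\|\leq1$ and if, for all $f_1,\ldots,f_m\in\mathcal V$, the Borel transform of $f_1\cdots f_m$ extends to $\mathcal U$ and is bounded there by $C^m\prod_i\|f_i\|/(m-1)!$.

For $\nu>0$ and $f\in\C[[\hbar]]$, we define
$$
|f|_\nu=\inf\Big(|f_0|+\sum_a\nu^{m_a}\prod_{i=1}^{m_a}\|f_{a,i}\|\Big)\in[0,+\infty],
$$
where the infimum runs over the countable decompositions $f=f_0+\sum_af_{a,1}\cdots f_{a,m_a}$ with $f_0\in\C$, $m_a\geq1$ and $f_{a,i}\in\mathcal V$. This quantity is submultiplicative and countably subadditive, and $|\hbar|_\nu\leq\nu$. If it is finite, $\hat f$ extends to $\mathcal U$ and
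\begin{equation}\label{eval}
\sup_{\mathcal U}|\hat f|\leq\sup_{m\geq1}\frac{(C/\nu)^m}{(m-1)!}\,|f|_\nu\leq e^{2C/\nu}\,|f|_\nu .
\end{equation}
For $f=\sum_\alpha f_\alpha t^\alpha\in\C[[t,\hbar]]$, we put $|f|_{r,\nu}=\sum_\alpha|f_\alpha|_\nu\,r^{|\alpha|}$. As series in $r$, we have $\sum_j|\partial_{t_j}f|_{r,\nu}=\partial_r|f|_{r,\nu}$.

\begin{definition}
An operator $P=\sum_\alpha p_\alpha(t,\hbar)(\hbar\partial_t)^\alpha$ on $\C[[t,\hbar]]$ has \emph{short range} if there are $C,r_0>0$ such that
$$
|Pf|_{r,\nu}\leq C\,|f|_{r+C\nu,\nu}\qquad\text{whenever }r+C\nu\leq r_0 .
$$
It is \emph{analytic} if its symbol $p(t,\tau,\hbar)=\sum_\alpha p_\alpha\tau^\alpha$ is holomorphic for $(t,\hbar)$ near $0$ and $\tau\in\C^{d-1}$, and is bounded there by $Ce^{C|\tau|}$. Its \emph{principal symbol} is then $p(t,\tau,0)$.
\end{definition}

Operators of short range form an algebra. An analytic operator has short range, because Cauchy's inequalities give $|p_\alpha|_{r,\nu}\leq C^{|\alpha|+1}/|\alpha|!$ for small $r$ and $\nu$, and one concludes with Taylor's formula in $r$.

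Analytic operators also form an algebra, and the principal symbol is multiplicative. Indeed, the symbol of a product is $\sum_\alpha\hbar^{|\alpha|}\partial_\tau^\alpha p\,\partial_t^\alpha\tilde p/\alpha!$, whose general term is bounded by $C(C|\hbar|)^{|\alpha|}e^{C|\tau|}$ on a smaller polydisc. Finally, an analytic operator with zero principal symbol is $\hbar$ times an analytic operator.

\subsection{Bounds on the transport operators}

\begin{lemma}\label{symbol}
The operator $T^0_{h,c}$ is analytic. Its principal symbol is $\exp\big(-\frac c\kappa\sum_j\ell_{h,j}(t)\tau_j\big)$.
\end{lemma}

\pf $T^0_{h,c}$ is the ordered exponential along $\gamma$ of the first order operator $\mathsf p$, whose coefficients are integrable by \eqref{decay}. By the method of characteristics,
$$
T^0_{h,c}f(t)=\phi(t,\hbar)\,f\big(t+\hbar\psi(t,\hbar)\big),
$$
with $\phi$ and $\psi$ holomorphic near $0$. Its symbol is $\phi\,e^{\psi\cdot\tau}$. At $\hbar=0$ this is the exponential of the integral along $\gamma$ of the symbol of $\mathsf p$. By \eqref{pq} and $\dd u=-2y\,\dd x$, that integral equals
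$$
\oint_{\mathcal A_h}\frac{\mu_c\,\dd x}{2y}-\frac c\kappa\sum_j\ell_{h,j}\tau_j .
$$
The first term vanishes by Lemma~\ref{analytic}. \epf

\begin{proposition}\label{range}
Fix $\kappa_0\in\C^*$. For every $L>0$ there is a finite set $\Omega_L\subset\Lambda+\kappa_0\Lambda$ with the following property. Consider either a segment $[0,1]\,\xi_*\subset\mathcal S_{\kappa_0}$, or a path as in Definition~\ref{defres}. There is a chain of discs $\mathcal U$ along it such that, for all $\kappa$ close to $\kappa_0$, one can choose the loops and a space $\mathcal V$ adapted to $\mathcal U$ for which
$$
T_{h,c}=T^0_{h,c}+\hbar\,T'_{h,c},\qquad T'_{h,c}\text{ of short range}.
$$
Neither $\mathcal U$ nor the constants depend on $\kappa$.
\end{proposition}

\pf The Borel transform of $I[q](\hbar_c)$ is $c^{-1}\hat I[q](\xi/c)$. We can write
$$
I[q](\hbar_c)=\hbar\,(I_0[q]+I_1[q]),\qquad I_0[q]\in\C,\quad I_1[q]\in\hbar\C[[\hbar]],
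$$
where the Borel transform of $I_1[q]$ is the derivative of that of $I[q](\hbar_c)$. We first construct $\mathcal U$ and $\mathcal V$ so that, for a fixed tube $K$,
\begin{equation}\label{Inorm}
|I_0[q]|+\|I_1[q]\|\leq\frac{C^n}{n!}\,\|q\|_K .
\end{equation}

For a segment, we apply Proposition~\ref{straight} to $\xi_*$ and to $-\xi_*/\kappa_0$. We take for $\mathcal V$ the series whose Borel transform is holomorphic and bounded on a thin convex neighbourhood of the segment, with the supremum norm. It is adapted to any chain of discs in this neighbourhood, and \eqref{Inorm} follows from Cauchy's inequality.

For a general path, we apply Proposition~\ref{deform} with length $2(L+2)\max(1,|\kappa_0|^{-1})$, and let $E$ be the union of the sets obtained for the different $h$. Put $\Omega_\kappa=E\cup\kappa E$. Choose $\rho<1$ so small that, for $\kappa$ near $\kappa_0$, the non-zero elements of $\Omega_\kappa$ have modulus greater than $2\rho$, and $2\rho\max(1,|\kappa|^{-1})$ is less than the radii given by the proposition. Let $E'$ be the set of sums of at most $(L+2)/\rho$ elements of $E$, and define
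$$
\Omega_L=E'+\kappa_0E' .
$$
The set $\Omega_\kappa^+$ associated with the length $L+1$ is contained in $E'+\kappa E'$.

After a small initial time, the given path stays at distance at least $3\delta$ from $\Omega_L$, for some $\delta\in(0,1)$. It thus stays at distance at least $2\delta$ from $\Omega_\kappa^+$ for $\kappa$ near $\kappa_0$. Let $\mathcal U$ consist of the disc of radius $\rho$ at the origin, followed by discs of radius $\delta$ along the path. By Lemma~\ref{product}, the space $\mathcal V$ defined by the norm $\|\cdot\|_{\Omega_\kappa,\delta',L+1}$ is adapted to $\mathcal U$, for some $\delta'>0$. Proposition~\ref{deform} and Cauchy's inequality give \eqref{Inorm}.

It remains to sum over the words. By \eqref{decay}, there is $r_1>0$ such that the Taylor series in $t$ of the coefficients of $\mathsf p/w$ and of $\mathsf q$ are majorised on $K$ by $C(1-r/r_1)^{-1}$. There are fewer than $2^n$ words with $n$ vertices. Hence, for $\nu\leq1$,
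$$
|T'_{h,c}f|_{r,\nu}\leq\sum_{n\geq0}\frac{C^n}{n!}\,\mathfrak p^n|f|_{r,\nu}=e^{C\mathfrak p}|f|_{r,\nu},\qquad\mathfrak p=\frac{1+\nu\,\partial_r}{1-r/r_1}.
$$
The right-hand side is the solution at time $C$ of a transport equation in $r$. As long as $r\leq r_1/2$, its speed is at most $2\nu$ and its growth rate at most $2$. It is therefore bounded by $e^{2C}|f|_{r+2C\nu,\nu}$ for $r$ and $\nu$ small. \epf

\subsection{A B\'ezout identity}

\begin{lemma}\label{bezout}
Let $a$ range over a bounded subset of $\C$ on which $\dist(na,\mathbb Z)\geq c_1n^{-2}$ for all integers $n\neq0$, with $c_1>0$. There are entire functions $A$ and $B$, bounded by $Ce^{C|\zeta|}$ uniformly in $a$, such that
$$
A(\zeta)\,(e^\zeta-1)+B(\zeta)\,(e^{a\zeta}-1)=\zeta .
$$
\end{lemma}

\pf The numbers $b_n=2\ii\pi n/(e^{2\ii\pi na}-1)$ are $O(|n|^3)$. Set
$$
B(\zeta)=\sum_{n\neq0}b_n\Big(\frac\zeta{2\ii\pi n}\Big)^5\,\frac{e^\zeta-1}{\zeta-2\ii\pi n}.
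$$
The last fraction is bounded by $e^{|\zeta|}$, so $B$ is entire with the required bound. We have $B(2\ii\pi n)=b_n$ for $n\ne0$. Thus $\zeta-B(\zeta)(e^{a\zeta}-1)$ vanishes on $2\ii\pi\mathbb Z$, and we let $A$ be its quotient by $e^\zeta-1$. The bound on $A$ is clear at distance at least $1$ from $2\ii\pi\mathbb Z$, and follows elsewhere from the maximum principle. \epf

\subsection{The partition function}

\begin{proposition}\label{zprop}
For every $\kappa_0\in\C^*$, the Taylor coefficients $z_\alpha\in\C[[\hbar]]$ of $z=\sum_\alpha z_\alpha t^\alpha$ at $\kappa=\kappa_0$ are resurgent with singularities in $\Lambda+\kappa_0\Lambda$. Their Borel transforms are holomorphic on $\mathcal S_{\kappa_0}$.
\end{proposition}

\pf Fix a segment or a path as in Proposition~\ref{range}, and the corresponding $\mathcal U$. We must show that $\hat z_\alpha$ extends to $\mathcal U$.

\medskip\noindent\emph{Step 1: choice of a contour in $\kappa$.} Put $a=-1/\kappa$. Let $Q$ be a small rectangle containing $-1/\kappa_0$ in its interior, so that Proposition~\ref{range} applies for all $a\in Q$. We take its horizontal sides off the real axis. We take its vertical sides at abscissae $a_\pm$ such that $\inf_{n\neq0}n^2\dist(na_\pm,\mathbb Z)>0$, which is the case for almost all real numbers. Lemma~\ref{bezout} then applies on $\partial Q$. In Steps 2 and 3 we assume $a\in\partial Q$, and the constants are uniform on $\partial Q$.

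\medskip\noindent\emph{Step 2: a first order system.} Let $\zeta_h=\sum_j\ell_{h,j}(t)\tau_j$, and let $A_h,B_h$ be the analytic operators with symbols $A(\zeta_h),B(\zeta_h)$. By Lemma~\ref{symbol}, the principal symbols of $T^0_{h,-\kappa}$ and $T^0_{h,1}$ are $e^{\zeta_h}$ and $e^{a\zeta_h}$. So Lemma~\ref{bezout} yields
$$
A_h(T^0_{h,-\kappa}-1)+B_h(T^0_{h,1}-1)=\sum_j\ell_{h,j}(t)\,\hbar\partial_{t_j}+\hbar P_h,
$$
with $P_h$ analytic. We apply this identity to $z$. Proposition~\ref{Tz} gives $(T^0_{h,c}-1)z=-\hbar T'_{h,c}z$. After division by $\hbar$ we find
$$
\sum_j\ell_{h,j}\,\partial_{t_j}z=-\big(P_h+A_hT'_{h,-\kappa}+B_hT'_{h,1}\big)z .
$$
Since $\ell(t)$ is invertible near $0$, we arrive at
\begin{equation}\label{first}
\partial_{t_j}z=K_jz,\qquad1\leq j\leq d-1,\qquad z|_{t=0}=1,
\end{equation}
where the operators $K_j$ have short range.

\medskip\noindent\emph{Step 3: iteration.} Define $z^{(0)}=1$ and
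$$
z^{(n+1)}(t)=\sum_jt_j\int_0^1(K_jz^{(n)})(\theta t)\,\dd\theta .
$$
The $K_j$ do not lower the total degree in $(t,\hbar)$, so each step raises it. Hence \eqref{first} implies $z=\sum_nz^{(n)}$ in $\C[[t,\hbar]]$. For some $C\geq1$ and $r_0>0$, we have
$$
|z^{(n+1)}|_{r,\nu}\leq C\int_0^r|z^{(n)}|_{r'+C\nu,\nu}\,\dd r'\qquad\text{if }r+C\nu\leq r_0 .
$$
By induction,
$$
|z^{(n)}|_{r,\nu}\leq\frac{C^n(r+nC\nu)^n}{n!}\qquad\text{if }r+nC\nu\leq r_0 .
$$
For $n\geq1$ we take $r=r_0/2$ and $\nu=r_0/(2nC)$. By \eqref{eval}, the Borel transform of the coefficient of $t^\alpha$ in $z^{(n)}$ extends to $\mathcal U$, and is bounded by
$$
\Big(\frac2{r_0}\Big)^{|\alpha|}e^{C'n}\,\frac{(Cr_0)^n}{n!}.
$$
This is summable in $n$. So $\hat z_\alpha$ extends to $\mathcal U$, with a bound uniform in $a\in\partial Q$.

\medskip\noindent\emph{Step 4: the Cauchy formula.} By (P2), each Taylor coefficient at $\xi=0$ of $\hat z_\alpha(\xi;a)$ is a Laurent polynomial in $a$. By Vitali's theorem, the extension to $\mathcal U$ is continuous in $a\in\partial Q$. The function
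$$
\xi\longmapsto\oint_{\partial Q}\frac{\dd a}{2\ii\pi}\,\frac{\hat z_\alpha(\xi;a)}{a+1/\kappa_0}
$$
is thus holomorphic on $\mathcal U$. Its Taylor series at $0$ is the Borel transform of $z_\alpha$ at $\kappa=\kappa_0$. \epf

\subsection{The cumulants (Proof of Theorems~\ref{th1} and~\ref{th2})}

Let $\mathcal R$ be the set of formal Laurent series in $\hbar$ which are resurgent with singularities in $\Lambda+\kappa\Lambda$, and whose Borel transform is holomorphic on $\mathcal S_\kappa$. It contains $\hbar$ and $\hbar^{-1}$, and is stable under multiplication by $\hbar^{-1}$, which differentiates the Borel transform. It is stable under products, by Lemma~\ref{product} and because $\mathcal S_\kappa$ is star-shaped. (The norms in that lemma are finite for resurgent series and suitable $\Omega$, by compactness of the set of paths.) So $\mathcal R$ is an algebra.

By Proposition~\ref{zprop}, $\mathcal R$ contains the Taylor coefficients of $z$, and therefore those of $\ln z$. If all the $p_j$ are at most $d-1$, the definition of $z$ gives
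$$
C_{p_1,\ldots,p_n}=\Big(-\frac\hbar\kappa\Big)^n\partial_{t_{p_1}}\cdots\partial_{t_{p_n}}\big(\hbar^{-2}F_{-2}+\hbar^{-1}F_{-1}+\ln z\big)\Big|_{t=0}\in\mathcal R .
$$
Moments are polynomials in the cumulants, so all joint moments of the $\sum_i\lambda_i^p$ with $p\leq d-1$ belong to $\mathcal R$.

Now let $p\geq d$. We take the coefficient of $x^{d-p-1}$ at infinity in \eqref{DS}, and differentiate with respect to polynomial $\varphi$ at $\varphi=0$. Since $V'$ has degree $d$, this expresses any joint moment containing the factor $\sum_i\lambda_i^p$ as a linear combination, with coefficients in $\C[\hbar,\hbar^{-1}]$, of moments of smaller total degree. By induction all joint moments belong to $\mathcal R$. Cumulants are polynomials in the moments, so every $C_{p_1,\ldots,p_n}$ belongs to $\mathcal R$. \hfill$\Box$

\end{document}
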